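# Rigid irregular connections have integral Stokes data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the irregular analogue of the Esnault–Groechenig integrality theorem, in every dimension and for every reductive group. An irreducible, cohomologically rigid connection with finite abelianization and quasi-unipotent formal monodromy has monodromy and Stokes matrices over a ring of algebraic integers. The main step is a structure theorem: such a connection is a direct summand of the Laplace transform of a regular holonomic D-module.

## 1. Introduction

Hohl [Ho] asks when the topological side of the irregular Riemann–Hilbert correspondence is defined over a subfield of $\mathbb C$, and what this implies for Stokes matrices. For regular connections, Simpson [Si] conjectured that rigidity forces the monodromy to be defined over a ring of algebraic integers. We prove the corresponding statement for cohomologically rigid connections with arbitrary singularities.

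### Definitions

Let $U$ be a dense open subset of a smooth connected projective complex variety $X$ of dimension $d$. A *connection* is an algebraic vector bundle with an integrable connection, not assumed regular. For a connection $A$ on a dense open subset of $X$, with inclusion $j$, put
$$IH^i(X,A)=\operatorname{Ext}^i_{\mathcal D_X}(\mathcal O_X,j_{!*}A).$$

Along a prime divisor of $X$, a connection decomposes formally, after a finite extension, as $\bigoplus\mathcal E^\varphi\otimes R_\varphi$ with $R_\varphi$ regular. The $\varphi$ are its *irregular values*. The eigenvalues of the residues of the $R_\varphi$ are its *exponents*. The connection is *quasi-unipotent* if all its exponents, along all prime divisors of $X$, are rational.

An *arc* in $U$ is a holomorphic germ $\gamma:(\mathbb C,0)\to X$ sending the punctured disc into $U$. Let $L$ be the local system of solutions of a connection $E$ on $U$. After ramification, $\gamma^*L$ carries its Stokes filtration: $L_{\le\varphi}$ consists of the solutions that are $e^\varphi$ times a function of moderate growth. Near each direction there are *splittings* $L=\bigoplus L_\varphi$ with $L_{\le\varphi}=\bigoplus_{\psi\le\varphi}L_\psi$; see [S2].

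**Definition.** Let $K\subset\mathbb C$ be a number field. A *Stokes lattice* for $E$ is a local system $\Lambda\subset L$ of finitely generated $\mathcal O_K$-modules such that:

- $\Lambda\otimes_{\mathcal O_K}\mathbb C=L$;
- for every arc and every direction, some splitting satisfies $\Lambda=\bigoplus(\Lambda\cap L_\varphi)$.

### Results

Let $G$ be a connected reductive group and $\mathcal P$ a flat algebraic $G$-bundle on $U$. Assume that:

- $\mathcal P$ is irreducible, that is, it has no flat reduction to a proper parabolic subgroup;
- its abelianization has finite order;
- it is cohomologically rigid: $IH^1(X,\mathcal P_{\mathfrak g^{\rm der}})=0$.

Let $E$ be the connection associated with $\mathcal P$ and any representation of $G$.

**Theorem A.** *If $E$ is quasi-unipotent, it has a Stokes lattice.*

In particular, the monodromy of $E$ is integral. Pull $E$ back to any smooth algebraic curve, and enlarge $K$ so that the finitely many modules $\Lambda\cap L_\varphi$ involved become free. Then all the generalized monodromy data of [Ho, §5.2], including Stokes and connection matrices, can be chosen in $GL_r(\mathcal O_K)$, where $r=\operatorname{rk}E$.

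**Theorem B.** *There is a semisimple regular holonomic module $R$ on $U\times\mathbb A^1_t$ such that $E$ is a direct summand of $\mathrm{pr}_{U+}(R\otimes\mathcal E^t)$. If $E$ is quasi-unipotent, the local systems defining the simple constituents of $R$ are quasi-unipotent, integral and arithmetic.*

Here *arithmetic* means that each $\ell$-adic completion has finite orbit under the absolute Galois group of a finitely generated field of definition. The relative Fontaine–Mazur conjecture (see [Pe]) would therefore imply that $E$ is of exponential-geometric origin. We do not prove this last assertion unconditionally.

### Previous results

For regular connections, integrality is due to Esnault–Groechenig [EG] for $GL_r$ and to Klevdal–Patrikis [KP] for general $G$.

For irregular connections, the best general result I know is Sabbah's [S1], for $X=\mathbb P^1$ and $G=GL_r$. In that case he obtains cyclotomic integers and exponential-geometric origin. His proof uses the Arinkin–Deligne–Katz algorithm, which is not available for other groups or in higher dimension. Fields of definition of hypergeometric Stokes data are studied in [BHHS], and Stokes data of particular rigid $G$-connections in [HJ]. Mochizuki [M3] proves boundedness for connections of bounded rank and irregularity in all dimensions.

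To my knowledge, Theorems A and B are new for irregular connections when $d>1$, and for general $G$ already on $\mathbb P^1$.

### Method

Dilating the real variable of the D'Agnolo–Kashiwara correspondence multiplies all irregular values by a positive constant. Rigidity makes the resulting family of connections algebraic. The family is homogeneous under dilation, so its inverse Fourier transform is fixed by dilation and is therefore regular.

That regular module need not be rigid, so [EG] does not apply to it. We show that it belongs to a finite set stable under $\ell$-adic companions, and then use the counting argument of [EG]. The use of Drinfeld's theorem follows [KP]. Related homogeneity properties of Fourier transforms appear in [IT] and [M4].

## 2. Preliminaries

### 2.1. Tensor structures

A *tensor structure* on a connection $E$ is a finite family $w$ of horizontal sections of the bundles $E^{\otimes a}\otimes(E^\vee)^{\otimes b}$. We require that, in some basis over a finite extension of the function field, $w$ has coordinates in $\overline{\mathbb Q}$ and a reductive stabilizer. The annihilator $\mathfrak a\subset\operatorname{End}E$ of $w$ is then a direct summand as a connection.

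If $E$ is semisimple, its differential Galois group $H$ is reductive. Up to conjugation, $H$ is the stabilizer of finitely many tensors over $\overline{\mathbb Q}$. We give $E$ the resulting tensor structure. Then $\mathfrak a$ is the connection $\mathfrak g(E)$ attached to $\operatorname{Lie}H$.

Call $E$ *rigid* if it is semisimple and
$$IH^0(X,\mathfrak g(E))=IH^1(X,\mathfrak g(E))=0.$$

The connections in Theorems A and B are rigid. Indeed, the Galois group $H\subset G$ of $\mathcal P$ lies in no proper parabolic subgroup. Hence it is reductive and $(\mathfrak g^{\rm der})^H=0$. Finite abelianization gives $\operatorname{Lie}H\subset\mathfrak g^{\rm der}$, so $\mathfrak g(E)$ is a summand of $\mathcal P_{\mathfrak g^{\rm der}}$. We prove both theorems for every rigid $E$.

### 2.2. Rescaling

The enhanced solution functor $\mathrm{Sol}^{\rm E}$ is fully faithful on holonomic complexes and compatible with the standard operations [DK1]. We apply it to algebraic modules through a compactification.

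For $\lambda>0$, the map $(y,a)\mapsto(y,\lambda a)$ of $Y\times\mathbb R$ acts on enhanced ind-sheaves on $Y$. It commutes with their six operations and sends the exponential $\mathbb E^f$ to $\mathbb E^{\lambda f}$. On a disc it preserves the image of $\mathrm{Sol}^{\rm E}$, by the normal form theorem [Ho, §5.3]. Membership in that image can be tested on discs [M2], so the image is preserved in every dimension.

We obtain an autoequivalence $M\mapsto M^{(\lambda)}$ of holonomic complexes, which is t-exact by [DK2]. It has the following properties.

- It commutes with direct and inverse images, tensor products, duality and minimal extensions. In particular it preserves $IH^i$.
- It sends $\mathcal E^f$ to $\mathcal E^{\lambda f}$.
- It does not change the local system of a connection. On an arc, it multiplies the irregular values by $\lambda$ and preserves the Stokes filtration and formal monodromy.

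Let $\mathrm{FT}$ be the partial Fourier transform from $U\times\mathbb A^1_t$ to $U\times\mathbb A^1_\tau$, with kernel $\mathcal E^{t\tau}$. Let $m_\lambda$ denote multiplication by $\lambda$ on the last coordinate.

**Lemma 2.1.** *Let $M$ be holonomic on $U\times\mathbb A^1_\tau$. If $M^{(\lambda)}\simeq m_\lambda^*M$ for some positive $\lambda\ne1$, then $R=\mathrm{FT}^{-1}M$ is regular.*

*Proof.* Write $\int$ for direct image along $\tau$. Then
$$R^{(\lambda)}\simeq\int M^{(\lambda)}\otimes\mathcal E^{-\lambda t\tau}\simeq\int m_\lambda^*(M\otimes\mathcal E^{-t\tau})\simeq R.$$
Pull $R$ back to a curve. At each point of the completed curve, the irregular values of each cohomology module form a finite set stable under multiplication by $\lambda$. They are therefore zero, and the curve criterion gives regularity. ∎

### 2.3. Families

Let $X'$ be a smooth projective compactification of $U$ with simple normal crossing boundary $D=\bigcup D_i$. We use the following test.

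**(M)** A holomorphic section of a meromorphic bundle on the complement of $D$ is meromorphic if, for each $i$, it is meromorphic on the transversal coordinate discs over some nonempty open subset of $D_i$.

To see this, apply Baire's theorem and the identity theorem to the Laurent coefficients, and then Hartogs' theorem at the crossings.

A meromorphic connection is *good* at a smooth point of its polar divisor $\{z=0\}$ if, after ramification, it has a formal decomposition there in which every nonzero $\varphi$ and $\varphi-\psi$ is a negative power of $z$ times a unit. This holds at general points of the divisor. At a good point the decomposition lifts to sectors, holomorphically in the other variables [S2].

Let $B$ be a connected complex manifold and $\tau:B\to\mathbb C^*$ a holomorphic function. A *$\tau$-family* is a meromorphic connection $\mathcal H$ on $(X'\times B,D\times B)$ that is good at the general points of every $D_i\times\{b\}$, with irregular values $\tau\varphi$, where $\varphi$ is independent of $B$. Such families are stable under tensor constructions and base change.

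**Lemma 2.2.** *Let $\mathcal H$ be a $\tau$-family.*

*(a) If $B$ is simply connected, every horizontal meromorphic section of a fibre $\mathcal H_b$ extends uniquely to a horizontal meromorphic section of $\mathcal H$.*

*(b) Suppose $\arg\tau$ is constant along a path from $b$ to $b'$. Then parallel transport is an algebraic isomorphism $(\mathcal H_b)^{(\lambda)}\simeq\mathcal H_{b'}$, where $\lambda=\tau(b')/\tau(b)$.*

*Proof.* (a) The section extends horizontally over $U\times B$. Fix a good point of $D_i\times\{b\}$ and a direction $\theta$, and decompose the section on a sector. Moderate growth on the fibre forces its $\varphi$-component to vanish unless $\varphi=0$ or the leading term of the exponential strictly decays at $\theta$. This is an open condition. By compactness of the circle of directions, the section has moderate growth near the chosen point. Now apply (M) on $X'\times B$.

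(b) It suffices to treat short paths. On a transversal disc through a good point, the order of the irregular values in any fixed direction is constant along the path. Sectorial splittings with parameters show that the Stokes filtration is constant as well. The Riemann–Hilbert correspondence on the disc makes parallel transport meromorphic there. Conclude by (M) and GAGA. ∎

## 3. Rigid connections admit all derivations

Let $k$ be an algebraically closed field of characteristic zero, and let $X/k$ be smooth and projective with function field $F$. Let $\delta$ be a derivation of $F$ preserving $k$. A *lift* of $\delta$ to a connection $E$ is an operator $\nabla_\delta$ on its generic fibre that satisfies the Leibniz rule and
$$[\nabla_\delta,\nabla_\xi]=\nabla_{[\delta,\xi]}\qquad(\xi\in\operatorname{Der}_kF).$$
The existence of a lift depends only on $\delta|_k$.

We will use the following observation twice.

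**(∗)** Let $\partial$ be an operator on a module $M$ that satisfies the Leibniz rule for a derivation of the base ring. For a submodule $N$, the map $N\to M/N$ induced by $\partial$ is linear. Hence $\partial$ preserves $N$ whenever $\operatorname{Hom}(N,M/N)=0$. This applies to a minimal extension inside its generic fibre.

**Proposition 3.1.** *Let $(E,w)$ be a connection with tensor structure on a dense open subset of $X$, with $IH^0(X,\mathfrak a)=IH^1(X,\mathfrak a)=0$. If $\delta$ kills all exponents of $E$, it has a unique lift killing $w$.*

*Proof.* Two such lifts differ by a horizontal section of $\mathfrak a$. This gives uniqueness.

Over a finite Galois extension of $F$, choose a basis in which $w$ has coordinates in $\overline{\mathbb Q}$, and apply $\delta$ to coordinates. Averaging over the Galois group gives a Leibniz operator $\nabla'_\delta$ on $E$ that kills $w$. Then
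$$c(\xi)=[\nabla_\xi,\nabla'_\delta]-\nabla_{[\xi,\delta]}$$
is a closed $\mathfrak a$-valued rational one-form. It defines, on a dense open subset, an extension of connections
$$0\to\mathfrak a\to\mathcal B\to\mathcal O\to0.\tag{1}$$
We must show that (1) splits.

Fix a prime divisor $v$, with étale coordinates $z,y_2,\dots,y_d$ such that $v=\{z=0\}$. Adding a $k$-derivation $\xi$ to $\delta$, and $\nabla_\xi$ to $\nabla'_\delta$, does not change $c$. So we may assume that $\delta$ kills these coordinates.

Over a finite extension of the completion $F_v$, there is a basis in which
$$\nabla_{z\partial_z}=z\partial_z+z\partial_z(\Phi)+C.$$
Here $\Phi$ is diagonal, and $C$ is a Jordan matrix respecting the blocks of $\Phi$ whose eigenvalues are the exponents. Thus $\delta C=0$, and the operator $\delta+\delta(\Phi)$ commutes with $\nabla_{z\partial_z}$.

It follows that $c(z\partial_z)$ is the $\nabla_{z\partial_z}$-derivative of an endomorphism. Taking the normalized trace to $F_v$ and projecting to $\mathfrak a$, we see that (1) splits as a sequence of $F_v\langle\partial_z\rangle$-modules.

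By (∗), the minimal extension over $\mathcal O_{X,v}\langle\partial_z\rangle$ is stable under the $\partial_{y_i}$, so it is the stalk of $j_{!*}$ at $v$. It also commutes with completion. Therefore the complex
$$0\to j_{!*}\mathfrak a\to j_{!*}\mathcal B\to\mathcal O_X\to0\tag{2}$$
is exact in codimension one.

The only possible homology of (2) is a module $T$ in the middle, supported in codimension at least two. The support condition for perverse sheaves gives $\operatorname{Ext}^1(\mathcal O_X,T)=0$. Hence $j_{!*}\mathcal B/j_{!*}\mathfrak a\simeq\mathcal O_X\oplus T$. A minimal extension has no nonzero torsion quotient, so $T=0$. Thus (2) is exact, and it splits because $IH^1(X,\mathfrak a)=0$. ∎

Lifts are solutions of inhomogeneous linear equations. So if they exist after an extension of the constant field, they exist over any field of definition stable under $\delta$. They are also regular wherever the connection and $\delta$ are regular, since a rational section with regular covariant derivative is regular.

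## 4. The Laplace representation

Let $E$ be rigid on $U$, with tensor structure $w$ and Galois group $H$. By Kedlaya and Mochizuki [Ke, M1], we can choose $X'\to X$ as in §2.3 such that $E$ is good everywhere on $(X',D)$, including at the crossings.

Mochizuki's deformation of irregular values [M1, §4.5] gives an $e^s$-family $\mathcal M$ over $\mathbb C_s$ with $\mathcal M_0=E$. His construction is over compact simply connected regions, and these families glue by Lemma 2.2(a). Lemma 2.2 also gives the following facts.

- The tensors $w$ extend to $\mathcal M$.
- Each group $\operatorname{Aut}(\mathcal M_s,w)$ is finite, since its Lie algebra is the space of horizontal sections of $\mathfrak a_s$, which is zero.
- For real $s$, we have $\mathcal M_s=E^{(e^s)}$.

**Proposition 4.1.** *For some $m\ge1$, the pair $(\mathcal M,w)$ descends along $u=e^{s/m}$ to an algebraic connection with tensors $(\mathcal N,w)$ on $U\times\mathbb G_m$.*

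*Proof.* **Step 1: an algebraic family over some curve.** Choose a countable algebraically closed field $k_0\subset\mathbb C$ over which $X$, $X'$, $E$ and $w$ are defined. The irregular values are defined over $k_0$, and the exponents lie in $k_0$. Choose a real number $\lambda_0>0$ transcendental over $k_0$.

The pair $(E^{(\lambda_0)},w)$ is defined over a finitely generated extension $k_1$ of $k_0(\lambda_0)$. By §2.2 it satisfies the cohomological hypotheses of Proposition 3.1, and it has the same exponents as $E$. So every $\delta\in\operatorname{Der}(k_1/k_0)$, extended by zero on $k_0(X)$, has a unique lift killing $w$. By uniqueness, these lifts are $k_1$-linear in $\delta$ and respect brackets.

Spreading out gives an integrable connection $\mathcal V$ with horizontal tensors on $U\times B$, where $B$ is a smooth $k_0$-variety with function field $k_1$. The inclusion $k_1\subset\mathbb C$ is a point $b_0\in B(\mathbb C)$, and $\mathcal V_{b_0}=E^{(\lambda_0)}$.

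Let $\tau$ be $\lambda_0$ regarded as a function on $B$. Since $b_0$ is generic over $k_0$, the irregular values of $\mathcal V$ along $D_i\times B$ are $\tau$ times those of $E$. After shrinking $B$ over $k_0$, the connection $\mathcal V$ is therefore a $\tau$-family. Restrict it to a smooth connected complex algebraic curve $S$ through $b_0$ on which $\tau$ is nonconstant.

**Step 2: periodicity.** Put $s_0=\log\lambda_0$. By Lemma 2.2(a), the identification $\mathcal V_{b_0}=\mathcal M_{s_0}$ extends to an isomorphism $\mathcal V\simeq(\log\tau)^*\mathcal M$ over the universal cover of $S$.

Choose a loop in $S$ along which $\tau$ has winding number $m>0$. It gives
$$(\mathcal M_{s_0},w)\simeq(\mathcal M_{s_0+2\pi im},w).$$
By Lemma 2.2(a) again, $(\mathcal M,w)$ is isomorphic to its translate by $2\pi im$. It therefore descends to an analytic family $(\mathcal N,w)$ over $\mathbb C^*_u$.

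**Step 3: algebraicity.** Replace $S$ by a finite cover on which $u=\tau^{1/m}$ is defined. The isomorphisms $(\mathcal V_b,w)\simeq(\mathcal N_{u(b)},w)$ form a locally constant sheaf of nonempty finite sets on $S$. After a further finite étale cover, we have $\mathcal V^{\rm an}\simeq u^*\mathcal N$, compatibly with $w$.

Replace $m$ by a suitable multiple and make the corresponding base change. By Abhyankar's lemma, the map $u:\overline S\to\mathbb P^1$ becomes unramified over $0$ and $\infty$. Small punctured discs at these two points then lift to $S$. So $\mathcal V$ extends $(\mathcal N,w)$ meromorphically to $X'\times\mathbb P^1$. A meromorphic connection on a projective manifold is algebraic, by [Ma] and GAGA. ∎

**Proposition 4.2.** *For every $\lambda>0$, there is an algebraic isomorphism $\mathcal N^{(\lambda)}\simeq m_{\lambda^{1/m}}^*\mathcal N$.*

*Proof.* Radial parallel transport gives a holomorphic horizontal isomorphism $\alpha$ on $U\times\mathbb C^*$ that respects $w$. By Lemma 2.2(b), it is algebraic on every fibre $U\times\{u\}$.

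Fix $x\in U$. Let $I$ be the set of pairs $(u,g)$, where $g$ is the value at $x$ of an algebraic, horizontal, $w$-preserving isomorphism between the two fibres over $u$.

On an affine neighbourhood $U_0$ of $x$, such isomorphisms are restrictions of sections of the Hom bundle over $U_0\times\mathbb G_m$. These sections form a countable union of finite-dimensional vector spaces. Hence $I$ is a countable union of constructible sets. The fibres of $I$ over $\mathbb G_m$ are finite, so each of these sets has dimension at most one.

One of them contains $(u,\alpha(x,u))$ for uncountably many $u$. By the identity theorem, $\alpha(x,\cdot)$ is an algebraic function. Being single-valued and holomorphic on $\mathbb C^*$, it is regular on $\mathbb G_m$.

Thus $\alpha$ is regular in $x$ and in $u$ separately. Embed the Hom bundle in a trivial bundle over $U_0\times\mathbb G_m$. By Baire's theorem, the Laurent expansion of $\alpha$ in $u$ is finite. Its coefficients are linear combinations of finitely many fibres $\alpha(\cdot,u)$, so they are regular. ∎

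Let $\kappa(u)=u^m$ and $\mathcal F=\kappa_*\mathcal N$. The Galois group of $\mathcal N$ fixes $w$ and contains that of $\mathcal N_1=E$, so it equals $H$. Hence $\mathcal N$ and $\mathcal F$ are semisimple.

Let $M$ be the minimal extension of $\mathcal F$ to $U\times\mathbb A^1_\tau$. Proposition 4.2 gives $M^{(\lambda)}\simeq m_\lambda^*M$. By Lemma 2.1, the semisimple module $R=\mathrm{FT}^{-1}M$ is regular. Moreover
$$\mathrm{pr}_{U+}(R\otimes\mathcal E^t)=\mathcal F_1=\bigoplus_{\zeta^m=1}\mathcal N_\zeta,$$
and this has $E$ as a summand. **This proves the first assertion of Theorem B.**

We need one more property of $\mathcal F$. For $u>0$ we have $\mathfrak g(\mathcal N)_u=\mathfrak g(E)^{(u^m)}$. So $IH^0$ and $IH^1$ of $\mathfrak g(\mathcal N)_u$ vanish for infinitely many $u$, and by generic base change they vanish for general $u$. Since $\kappa^*\mathfrak g(\mathcal F)$ is a summand of $\bigoplus_\zeta m_\zeta^*\mathfrak g(\mathcal N)$, we get
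$$IH^i(X,\mathfrak g(\mathcal F)_\tau)=0\qquad(i=0,1;\ \tau\text{ general}).\tag{3}$$

## 5. Stokes data of a Laplace transform

Choose a dense open $U'\subset U$ and a hypersurface $\Sigma\subset U'\times\mathbb A^1$, finite étale over $U'$, such that the solution complex of $R$ is locally constant on $\Sigma$ and on its complement $j:W\hookrightarrow U'\times\mathbb A^1$. Put $Z=W\sqcup\Sigma$.

A semisimple local system $\mathbb L$ on $Z$ defines the semisimple perverse sheaf
$$P(\mathbb L)=j_*\mathbb L_W[d+1]\oplus\mathbb L_\Sigma[d].$$
Let $R(\mathbb L)$ be the regular module whose perverse solution complex is $P(\mathbb L)$. Let $\mathcal F(\mathbb L)$ be the restriction of $\mathrm{FT}\,R(\mathbb L)$ to $U'\times\mathbb G_m$. Over $U'$, our module $R$ is $R(\mathbb L_0)$ for some $\mathbb L_0$.

Write $Q_x=P(\mathbb L)|_{\{x\}\times\mathbb C}[-d]$. By the compatibilities of [DK1], the enhanced solution complex of $\mathcal F(\mathbb L)$ is $\mathbb C^{\rm E}\overset+\otimes\mathcal G$. Here $\mathcal G$ is the direct image with proper supports along $t$ whose stalks are
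$$\mathcal G_{x,\tau,a}=R\Gamma_c(\{\operatorname{Re}(\tau t)\ge-a\},Q_x).\tag{4}$$
Locally in $(x,\tau)$, this vanishes for $a\ll0$ and is a local system in degree zero for $a\gg0$. So $\mathcal F(\mathbb L)$ is a connection, and that local system is its sheaf of solutions.

The next computation is a relative version of the one in [DHMS].

**Proposition 5.1.** *Fix $\tau\ne0$, and let $\gamma$ be an arc in $U'$.*

*(a) If $\mathbb L$ is defined over $\mathcal O_K$, then $\mathcal F(\mathbb L)_\tau$ has a Stokes lattice on $U'$.*

*(b) Quasi-unipotence of the formal monodromy of $\gamma^*\mathcal F(\mathbb L)_\tau$ is unchanged when $\mathbb L$ is conjugated by $\sigma\in\operatorname{Aut}(\mathbb C)$.*

*(c) If $\mathbb L$ has quasi-unipotent local monodromy at infinity, this formal monodromy is quasi-unipotent.*

*Proof.* Changing the coordinate $t$, we may assume $\tau=1$. Put $H_a=\{\operatorname{Re}t\ge-a\}$. After ramifying the arc, the singular points of $Q_{\gamma(z)}$ are meromorphic functions $c_i(z)$.

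For each polar part $\varphi$ that occurs among the $c_i$, let $B_\varphi(z)$ be the closed square with centre $\varphi(z)$, sides parallel to the axes, and half-side $\rho$. Take $\rho$ large. For small $z$, the interior of this square contains exactly those $c_i(z)$ whose polar part is $\varphi$.

Fix a direction $\theta$. Choose $\nu\in\mathbb C$ with $\operatorname{Re}\nu>0$, not parallel to the limiting direction at $\theta$ of any nonzero difference $\varphi-\psi$. On a small sector around $\theta$, the half-strips
$$N_\varphi(z)=B_\varphi(z)+\mathbb R_{\ge0}\nu$$
are disjoint. Their complement is simply connected, so $Q$ is constant there.

The sets $H_a$ and $H_a\cap N_\varphi$ have no compactly supported cohomology with constant coefficients. Hence neither does $H_a\setminus\bigcup N_\varphi$, and restriction gives an isomorphism
$$R\Gamma_c(H_a,Q)\xrightarrow{\sim}\bigoplus_\varphi R\Gamma_c(H_a\cap N_\varphi,Q).\tag{5}$$

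The $\varphi$-summand vanishes for $a\le-\operatorname{Re}\varphi-\rho$. It equals $L_\varphi:=H_c^0(N_\varphi,Q)$ for $a\ge-\operatorname{Re}\varphi+\rho$. The cone of its restriction to the latter region is supported in a strip of width $2\rho$. That cone maps to zero in its translates by more than $2\rho$, so convolution with $\mathbb C^{\rm E}$ kills it.

On the sector, the enhanced solution complex is therefore $\bigoplus L_\varphi\otimes\mathbb E^{\operatorname{Re}\varphi}$. Thus (5), for $a\gg0$, is a splitting of the Stokes filtration.

The isomorphism (5) holds with any coefficients. For (a), take $\Lambda$ to be the image of $H_c^0(H_a,Q)$ computed over $\mathcal O_K$, with $a\gg0$. For (b), observe that conjugating $\mathbb L$ conjugates the Stokes-filtered local system, and hence the monodromy of its graded pieces.

For (c), let $\Omega_\varphi$ be $B_\varphi$ with its right edge removed. A section of $L_{\le\varphi}$ restricts to zero on $\{\operatorname{Re}t\ge\operatorname{Re}\varphi+\rho\}$. Since $H_c^{-1}$ of this half-plane vanishes, the section lifts uniquely to $H_c^0$ of the complementary strip in $H_a$. Restrict this lift to $\Omega_\varphi$. The resulting map does not depend on $\nu$, and (5) shows that it induces an isomorphism
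$$\operatorname{gr}_\varphi L\simeq H_c^0(\Omega_\varphi,Q)$$
of local systems around the whole circle.

Now translate $t$ by $\varphi(z)$. The square becomes fixed, and its singular points stay in its interior as $z\to0$. By proper base change, $\operatorname{gr}_\varphi L$ with its monodromy is $H_c^0(\Omega_\varphi,\Psi_zQ)$, where $\Psi_z$ denotes nearby cycles. The monodromy on nearby cycles of a quasi-unipotent constructible complex is quasi-unipotent, as one sees on an embedded resolution; see [Ka]. ∎

**Lemma 5.2.** *Let $\Lambda$ be a Stokes lattice for $E_1\oplus E_2$. If the sub-local system $L_1$ is defined over $K$, then $\Lambda\cap L_1$ is a Stokes lattice for $E_1$.*

*Proof.* Work with Stokes-filtered local systems on the circle of a ramified arc. We use induction on the number of irregular values, the case of one value being trivial.

Let $k$ be the largest pole order of a difference of irregular values. Put two values in the same class if their difference has smaller pole order. This defines a coarse Stokes filtration indexed by classes $c$.

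Let $I$ be an open interval of length $\pi/k$ with generic endpoints. Each pair of classes changes order exactly once in $I$. We construct an integral coarse splitting over $I$, working from left to right.

At a Stokes direction $\theta$, the splitting already constructed and an integral splitting near $\theta$ differ by an integral block-unipotent matrix $g$. This matrix is triangular for the order just before $\theta$. The pairs that have not yet changed order and those that have already done so form complementary closed sets of positive roots. Hence $g=g_1g_2$ over $\mathcal O_K$, with $g_1$ and $g_2$ supported on these two sets respectively.

The factor $g_1$ respects the filtration everywhere to the left of $\theta$, and $g_2$ respects it near $\theta$. Modifying the two splittings by $g_1$ and $g_2^{-1}$ makes them agree.

For a splitting over all of $I$, we have $L_c=\Gamma(I,L_{\le c})$. This description is compatible with $L=L_1\oplus L_2$. Therefore
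$$\Lambda\cap L_1=\bigoplus_c(\Lambda\cap L_c\cap L_1),\qquad \Lambda\cap L_c\cap L_1\simeq\operatorname{gr}_c\Lambda\cap\operatorname{gr}_cL_1.$$
Each $\operatorname{gr}_cL$ is a Stokes-filtered local system with fewer irregular values and with Stokes lattice $\operatorname{gr}_c\Lambda$. The induction hypothesis refines the displayed decomposition to the required splitting. ∎

## 6. A finite set of local systems

For an object $V$ of a Tannakian category, let $\mathfrak g_n(V)\subset V\otimes V^\vee$ be the annihilator of all invariants in $V^{\otimes a}\otimes(V^\vee)^{\otimes b}$ with $a+b\le n$. If $V$ is semisimple, then $\mathfrak g(V)$ is a summand of $\mathfrak g_n(V)$, with equality for large $n$.

Call a perverse sheaf *negligible* if its Fourier transform is generically zero. Call a semisimple local system $\mathbb L$ on $Z$ *$n$-rigid* if $P(\mathbb L)$ has no negligible constituent and
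$$IH^i\big(X,\mathfrak g_n(\mathcal F(\mathbb L))_\tau\big)=0\qquad(i=0,1;\ \tau\text{ general}).\tag{6}$$
By (3), $\mathbb L_0$ is $n$-rigid for some $n$, which we now fix.

The same definition applies to tame $\ell$-adic local systems on a reduction of $Z$ to $\overline{\mathbb F}_p$, using Deligne's Fourier transform. Fix a normal crossing compactification of $Z$.

**Proposition 6.1.**

*(a) For fixed ranks, $n$-rigidity is a constructible condition, defined over $\mathbb Q$, on the monodromy matrices of $\mathbb L$.*

*(b) The geometric data have a model over a finitely generated ring $A\subset\mathbb C$ with the following property. For every $s\in\operatorname{Spec}A(\overline{\mathbb F}_p)$ and every $\ell\ne p$, a semisimple tame $\ell$-adic local system on $Z_s$ is $n$-rigid if and only if its lift to $Z$ is $n$-rigid.*

*Proof.* We first express the condition without the Fourier transform.

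A perverse sheaf on $U'\times\mathbb A^1$ that is tame on the general line $\{x\}\times\mathbb A^1$ is negligible exactly when it is lisse on that line. Indeed, the generic rank of its Fourier transform is the total dimension of its vanishing cycles there. Over $\mathbb C$ there is no tameness condition.

Let $\mathcal C$ be the quotient of the category of perverse sheaves by the negligible ones. The generic fibre of the Fourier transform is an exact, fully faithful functor on $\mathcal C$, with image stable under subquotients. It takes additive convolution over $U'$ to tensor product, and $P^\vee=[-1]^*\mathbb DP$ to the dual.

Over $\mathbb C$ we use the de Rham functor here. This dualizes $\mathcal F(\mathbb L)$ and changes the sign of $\tau$, neither of which affects (6).

Thus $\mathfrak g_n(P(\mathbb L))$ can be constructed in $\mathcal C$. The construction uses only convolutions of boundedly many copies of $P(\mathbb L)$ and its dual, their subquotients, and morphisms between these.

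Take the semisimple representative of $\mathfrak g_n(P(\mathbb L))$ with no negligible constituent, and let $\mathcal A$ be its intermediate extension to $X\times\mathbb A^1$. The Fourier transform of $\mathcal A$ is the intermediate extension of $\mathfrak g_n(\mathcal F(\mathbb L))$. The Fourier transform also commutes with direct image under $q:X\times\mathbb A^1\to\mathbb A^1$. Hence (6) says:
$${}^pH^{i-d}(Rq_*\mathcal A)\text{ is negligible for }i=0,1.\tag{7}$$

(a) Only finitely many operations and stratifications occur in (7), and they are independent of $\mathbb L$. Fix compatible finite triangulations. Constructible complexes become complexes of representations of the face posets. Each operation is computed by linear duality and fixed finite complexes of bimodules over $\mathbb Z$.

All vector spaces that occur have dimensions bounded in terms of the ranks of $\mathbb L$. So the condition is a first-order property of the monodromy matrices, with integer coefficients. Chevalley's theorem gives (a). Compare [BW].

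(b) This is the spreading-out argument of [BBD, §6.1], with the uniformity of [KL, §3]. We recall why the choices do not depend on the sheaf or on $\ell$.

Take $A$ smooth over $\mathbb Z$. Lift $s$ to an embedding of $A$ into the Witt ring $V$ of $\overline{\mathbb F}_p$, and embed $V$ in $\mathbb C$ over $A$. Tame local systems on $Z_s$ extend uniquely to $Z_V$.

Call a complex *adapted* to a stratification if its cohomology sheaves are lisse on the strata. Given a morphism and a stratification of its source, we can localize $A$ and stratify the target so that both direct images of all adapted complexes are adapted and commute with passage to the two geometric fibres. The same holds for duality.

To prove this, reduce by dévissage to extensions by zero of lisse sheaves on strata. Resolution of singularities over $\operatorname{Frac}A$, and stratification of the target, reduce further to complements of relative normal crossing divisors in smooth proper families. These choices involve only the morphism and the stratification. Every lisse sheaf on such a complement is tame by Abhyankar's lemma, because the generic characteristic is zero. The assertion then follows from tame local acyclicity [SGA, Th. finitude, Appendice].

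Apply this to the finitely many operations in (7), to the inclusions of strata, and to the operations computing Hom groups. Choose the strata to have relative normal crossing compactifications. As in [BBD, 6.1.9], restriction to either geometric fibre is then fully faithful on adapted complexes. It commutes with perverse cohomology and intermediate extension, and identifies subquotients.

The whole construction can therefore be carried out over $V$. For the resulting tame sheaves, negligibility is determined by the ranks on the strata, which agree on the two fibres. ∎

**Lemma 6.2.** *Suppose that $\mathbb L$ is $n$-rigid and that $\mathcal F(\mathbb L)_\tau$ is quasi-unipotent for general $\tau$. Then every derivation of $\mathbb C$ lifts to the regular connection with solution sheaf $\mathbb L$, on each component of $Z$.*

*Proof.* Extend the derivation $\delta$ to $\mathbb C(X)$, and then to $k(X)$, where $k=\overline{\mathbb C(\tau)}$ and $\delta\tau=0$. Give $\mathcal F(\mathbb L)$ the tensor structure $w$ of its Galois group. By (6) and generic base change, Proposition 3.1 applies over $k$. It gives a unique lift $\nabla_\delta$ killing $w$.

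By uniqueness, this lift descends to $\mathbb C(X)(\tau)$. It also commutes with $\nabla_{\partial_\tau}$, since the commutator is a lift of the zero derivation killing $w$.

Since there are no negligible constituents, $\mathrm{FT}\,R(\mathbb L)$ is the minimal extension of its generic fibre. By (∗), $\nabla_\delta$ preserves $\mathbb C(X)\otimes\mathrm{FT}\,R(\mathbb L)$, where it commutes with $\tau$ and $\partial_\tau$. It therefore acts on $\mathbb C(X)\otimes R(\mathbb L)$, commuting with $t$ and $\partial_t$.

Localizing gives the lift on $W$. For a component $\Sigma_1$ of $\Sigma$, let $c\in\mathbb C(\Sigma_1)$ be the restriction of $t$. The connection on $\Sigma_1$ is the kernel of $t-c$ after extending scalars to $\mathbb C(\Sigma_1)$. The operator $\nabla_\delta+\delta(c)\partial_t$ preserves this kernel and is the required lift. ∎

From now on, assume that $E$ is quasi-unipotent.

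**Lemma 6.3.** *The local monodromies of $\mathbb L_0$ at infinity are quasi-unipotent.*

*Proof.* We use Brieskorn's argument [Br]. The exponents of $\mathcal N$ along the divisors $D_i\times\mathbb G_m$ are those of $E$. So the general fibre of $\mathcal F(\mathbb L_0)$ is quasi-unipotent. By Propositions 5.1(b) and 6.1(a), Lemma 6.2 applies to every conjugate $\mathbb L_0^\sigma$ with $\sigma\in\operatorname{Aut}(\mathbb C)$.

A regular connection to which all derivations of $\mathbb C$ lift has algebraic exponents. Indeed, with coordinates as in Proposition 3.1, write formally $\nabla_{z\partial_z}=z\partial_z+C$ and $\nabla_\delta=\delta+\sum A_iz^i$. Commutation gives $\delta C=[C,A_0]$. So every derivation kills the coefficients of the characteristic polynomial of $C$.

Let $\mu=e^{2\pi i\alpha}$ be a local monodromy eigenvalue of $\mathbb L_0$. Every $\sigma(\mu)$ lies in the countable set $\exp(2\pi i\overline{\mathbb Q})$, so $\mu$ is algebraic. Since $\alpha$ is also algebraic, the Gelfond–Schneider theorem gives $\alpha\in\mathbb Q$. ∎

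Choose $N$ such that all these eigenvalues are $N$-th roots of unity. Let $\mathcal S$ be the set of isomorphism classes of $n$-rigid local systems on $Z$ that have the same ranks as $\mathbb L_0$ and whose local monodromy eigenvalues along the boundary components are $N$-th roots of unity.

**Proposition 6.4.** *The set $\mathcal S$ is finite, and its members are defined over $\overline{\mathbb Q}$.*

*Proof.* By Proposition 6.1(a), $\mathcal S$ is a $\mathbb Q$-constructible subset of a character variety. It suffices to show that it is countable.

Let $k$ be a countable algebraically closed field of definition of $Z$, and let $\mathbb L\in\mathcal S$. Spread the corresponding regular connection out to a relative connection on $Z\times B$, where $B$ is a smooth connected $k$-variety and the original connection is the fibre at a $k$-generic point.

By Proposition 5.1(c) and Lemma 6.2, all derivations lift. After shrinking $B$, a basis of its vector fields therefore lifts to operators commuting with the relative connection. The flows of these vector fields show that the monodromy is constant on $B(\mathbb C)$ up to conjugacy.

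Since $B(k)\ne\emptyset$, the local system $\mathbb L$ is the solution sheaf of a connection defined over $k$. There are only countably many such connections. ∎

## 7. Integrality

We use the following results for smooth varieties over finite fields. All places $\mathfrak l,\mathfrak l'$ of $\overline{\mathbb Q}$ are finite and prime to the characteristic.

1. An irreducible $\mathfrak l$-adic local system with determinant of finite order is pure of weight zero. It has an $\mathfrak l'$-adic *companion*, with the same Frobenius characteristic polynomials [La, Dr]. Companions preserve geometric irreducibility, geometric isomorphism, tameness, and the orders of local monodromy eigenvalues; see [EG, §3].
2. The pro-semisimple completion of the arithmetic fundamental group is independent of $\mathfrak l$, compatibly with Frobenius classes [Dr, Theorem 1.4.1].
3. Intermediate extensions of pure companions have the same trace functions (Gabber; see [Fu]). On a projective variety, $IH^i$ of a pure sheaf of weight zero is pure of weight $i$ [BBD].

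**Proposition 7.1.** *Every member of $\mathcal S$ is defined over a ring of algebraic integers and is arithmetic.*

*Proof.* Since $\mathcal S$ is finite, there is a place $\mathfrak l$ at which all its members are integral. Let $\mathfrak l'$ be any finite place. Choose $s$ as in Proposition 6.1(b), with characteristic $p$ prime to $\mathfrak l$, $\mathfrak l'$, $N$, and the orders of the residual monodromy groups at $\mathfrak l$.

Let $\mathcal S_{s,\mathfrak l}$ be the set of classes of tame $\mathfrak l$-adic local systems on $Z_s$ satisfying the conditions that define $\mathcal S$. Define $\mathcal S_{s,\mathfrak l'}$ likewise. Tame specialization and Proposition 6.1 give injections
$$\mathcal S_{s,\mathfrak l}\hookrightarrow\mathcal S,\qquad\mathcal S_{s,\mathfrak l'}\hookrightarrow\mathcal S.$$
The first is bijective, because all members of $\mathcal S$ have $\mathfrak l$-adic monodromy of order prime to $p$.

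The finite set $\mathcal S_{s,\mathfrak l}$ is stable under Frobenius. So all irreducible constituents of its members descend to one finite field. After twisting, they have determinants of finite order [De, §1.3].

Take companions of the constituents. This gives an injective map $\mathbb L\mapsto\mathbb L'$ on geometric isomorphism classes. We claim that $\mathbb L'\in\mathcal S_{s,\mathfrak l'}$. By result 1, only $n$-rigidity needs proof.

Corresponding constituents of $P(\mathbb L)$ and $P(\mathbb L')$ have the same trace functions. So do their Fourier transforms, taken with the same additive character. In particular $P(\mathbb L')$ has no negligible constituent.

On a common dense open subset, $\mathcal F(\mathbb L)$ and $\mathcal F(\mathbb L')$ are therefore sums of geometrically irreducible companions. Twist corresponding summands by the same constant so that their determinants have finite order. After extending the finite field, the arithmetic and geometric monodromy groups coincide and have semisimple identity component [De, §1.3].

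By result 2, the sheaves $\mathfrak g_n(\mathcal F(\mathbb L))$ and $\mathfrak g_n(\mathcal F(\mathbb L'))$ are companions. They are pure of weight zero. For general $\tau$, result 3 shows that their intersection complexes on $X_s\times\{\tau\}$ have the same $L$-function. Purity separates the cohomological degrees, so the groups $IH^i$ have the same dimensions. This proves the claim.

We conclude that
$$|\mathcal S|=|\mathcal S_{s,\mathfrak l}|\le|\mathcal S_{s,\mathfrak l'}|\le|\mathcal S|.$$
Every member of $\mathcal S$ thus comes from a continuous $\mathfrak l'$-adic representation of a profinite group. Since $\mathfrak l'$ was arbitrary, the traces of its irreducible constituents are algebraic integers. By [Ba], these constituents preserve lattices over the integers of a number field.

Finally, by (7), the conditions defining $\mathcal S$ are intrinsic conditions on étale sheaves. The Galois group of a finitely generated field of definition therefore permutes the finite set of $\mathfrak l'$-adic completions. This is arithmeticity. ∎

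Applied to $\mathbb L_0$, Lemma 6.3 and Proposition 7.1 **complete the proof of Theorem B.**

**Proof of Theorem A.** By Propositions 7.1 and 5.1(a), the connection $\mathcal F_1|_{U'}$ has a Stokes lattice over some $\mathcal O_K$.

By the Riemann–Hilbert correspondence on discs and (M), the endomorphisms of this connection are the endomorphisms of its local system that preserve the Stokes filtrations on all arcs. They therefore form a finite-dimensional algebra defined over $K$. Every idempotent of this algebra is conjugate to one defined over $\overline{\mathbb Q}$.

After enlarging $K$, we may thus realize $E|_{U'}$ as a summand whose local system is defined over $K$. Lemma 5.2 gives it a Stokes lattice $\Lambda$. Since $\pi_1(U')\to\pi_1(U)$ is surjective, $\Lambda$ extends to a local system on $U$.

It remains to treat an arc $\gamma$ in $U$ that lies outside $U'$. Lift it to the good model $X'$. In local coordinates put $\gamma'(z)=\gamma(z)+z^kv$, with $k$ large and $v$ a general vector. Then $\gamma'$ is an arc in $U'$.

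The two arcs have the same boundary values on the real blow-up of $X'$ along $D$. The irregular values of $E$ have the same polar parts on both. The sectorial splittings of the good connection $E$ therefore identify their Stokes filtrations, compatibly with parallel transport and hence with $\Lambda$. An integral splitting for $\gamma'$ gives one for $\gamma$. ∎
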